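\documentclass[10pt,a4paper]{amsart}
\usepackage{enumerate,amssymb}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\idealm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tens}[1]{\langle #1 \rangle}
\newcommand{\set}[1]{\{#1\}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\title[Inseparable compressions of cyclic extensions]
{Inseparable compressions of cyclic extensions in characteristic $2$}
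\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cyclic group of order $8$ has essential dimension $2$ over every field of characteristic $2$.
This disproves the conjecture of Ledet that $\bZ/p^n\bZ$ has essential dimension $n$ in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

The essential dimension $\ed_k(G)$ of a finite group $G$, introduced by Buhler and Reichstein \cite{BR},
counts the parameters needed to write down a Galois extension with group $G$ of a field containing $k$.
For $p$-groups over fields containing a primitive $p$-th root of unity
it was computed by Florence \cite{Fl} in the cyclic case and by Karpenko and Merkurjev \cite{KM} in general.
Much less is known in characteristic $p$.
There, Artin--Schreier--Witt theory describes a cyclic extension of degree $p^n$ by a Witt vector of length $n$,
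so that $\ed_k(\bZ/p^n\bZ) \leq n$.
Ledet \cite{Le} conjectured that
\[
\ed_k(\bZ/p^n\bZ) = n .
\]
This holds for $n \leq 2$, and to our knowledge no case with $n \geq 3$ has been decided.
Reichstein and Vistoli \cite{RV} showed that a single parameter suffices if extensions of degree prime to $p$ are allowed,
which rules out the usual methods for lower bounds.
Brosnan, Reichstein and Vistoli \cite{BRV} derived consequences of the conjecture in characteristic $0$,
and Tossici \cite{To} extended it to commutative unipotent group schemes.

In this paper we show that the conjecture is false in its first open case, $p^n = 8$ (Theorem \ref{thm:main}).
It follows that for $p = 2$ it fails for every $n \geq 3$, by an amount that grows linearly in $n$ (Theorem \ref{thm:higher}).

\bigskip

We recall the definition.
The number $\ed_k(G)$ is the least $r$ such that, for every field $F \supset k$,
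every class in $H^1(F,G)$ comes from an intermediate field of transcendence degree at most $r$ over $k$.
It does not increase when $k$ is enlarged.
If $W$ is any faithful finite-dimensional representation of $G$ over $k$,
then $\ed_k(G)$ is also the least transcendence degree of a $G$-stable intermediate field of $k(W)/k$ on which $G$ acts faithfully.
Such a field is called a \emph{compression} of $k(W)$.
See \cite{BF} and \cite{Me} for these facts over an arbitrary field.

\begin{thm} \label{thm:main}
Let $k$ be any field of characteristic $2$. Then $\ed_k(\bZ/8\bZ) = 2$.
\end{thm}

By a theorem of Dolgachev \cite{Do}, a rational surface in characteristic $2$ has no birational automorphism of order $8$.
A compression to dimension $2$ is therefore necessarily inseparable (Remark \ref{rem:inseparable}).

Ours comes from an elliptic curve $E$ over $\bF_2(\eps)$ with a point $T$ of order $4$.
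This curve acquires many points over the coverings of the $\eps$-line given by additive polynomials.
Composites of such coverings are again of this kind, and their twisted forms are rational curves,
so passing to one of them does not affect the essential dimension.
Over a suitable twisted form we find a point $P$ whose Galois conjugates are the eight points
$P + \bZ T$ and $P - A + \bZ T$, where $A$ is algebraic over $\bF_2(\eps)$.
These points generate a field of transcendence degree at most $2$.
To obtain $P$ we halve a sum of explicit points $P_{\lambda_i}$,
which is possible, after a purely inseparable extension, when $\sum_i \lambda_i \wedge \lambda_i^{-1} = 0$.
Most of the work consists in finding such a relation with the right Galois behaviour.

\begin{conv}
From now on all fields have characteristic $2$.
We write $\wp(z) = z^2 + z$, and $\Tr$ is the trace from a finite field to $\bF_2$.
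Tensor products without a subscript are over $\bF_2$.
For a nonzero element $\lambda$ of a field we put
\[
\tens{\lambda} = \lambda \otimes \lambda^{-1}, \qquad
\kappa(\lambda) = \tens{\lambda} + \tens{\lambda^{-1}}, \qquad
c(\lambda) = \lambda + \lambda^{-1}.
\]
The additive map $u \otimes v \mapsto u^2 v$ sends $\kappa(\lambda)$ to $c(\lambda)$.
We will use that a field of characteristic $2$ has cohomological $2$-dimension at most $1$ \cite[II.2.2]{Se}.
\end{conv}

Section \ref{sec:prelim} introduces the coverings and the points $P_\lambda$.
Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main},
and Section \ref{sec:higher} treats cyclic groups of higher order.

\section{Preliminaries on additive coverings} \label{sec:prelim}

In Sections \ref{subsec:coverings}--\ref{subsec:points},
$\Omega$ is an algebraic closure of an infinite field $M_0$,
$\cG = \Aut(\Omega/M_0)$, and $\eps$ is an indeterminate.

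\subsection{Additive coverings and their twisted forms} \label{subsec:coverings}

In an algebraic closure of $\Omega(\eps)$ choose elements $u_a$, for $a \in \Omega$, with
\[
u_a^2 + u_a = a \eps, \qquad u_{a+b} = u_a + u_b .
\]
(Choose them first on an $\bF_2$-basis of $\Omega$.)
For a finite subgroup $V \subset \Omega$ let $F_V$ be the field generated over $\Omega(\eps)$ by the $u_a$ with $a \in V$.
It is Galois over $\Omega(\eps)$ with group $\Hom(V,\bF_2)$.
Let $F_\infty$ be the perfect closure of the union of all $F_V$.

\begin{lem} \label{lem:linear}
Suppose $\eps = \psi(w)$ for a separable additive polynomial $\psi$ over $\Omega$.
Then $w \in F_\infty$, and $b w^{2^j} \in \wp(F_\infty)$ for all $b \in \Omega$ and $j \geq 0$.
\end{lem}
\begin{proof}
The extension $\Omega(w)/\Omega(\eps)$ is Galois with group $\Ker \psi$, so it is generated by its quadratic subextensions.
The fixed field of a subgroup $U$ of index $2$ is generated by $w' = \prod_{u \in U}(w+u)$,
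and $\eps = b_1 w'^2 + b_2 w'$ with $b_1, b_2 \in \Omega^*$.
Then $\wp(b_1 w'/b_2) = (b_1/b_2^2)\eps$, so $w' \in F_\infty$. This proves the first assertion.

For the second we may assume $j = 0$ and $b \neq 0$, since $\Omega$ is perfect.
If $\wp(w_1) = bw$, then $\eps$ is a separable additive polynomial in $w_1$, and the first assertion applies to $w_1$.
\end{proof}

\begin{defn}
Let $V \subset \Omega$ be a finite $\cG$-stable subgroup.
A \emph{twisting} of $V$ is a locally constant map $\sigma \mapsto e_\sigma$ from $\cG$ to $\Hom(V,\bF_2)$ satisfying
\[
e_{\sigma\tau}(a) = e_\sigma(\tau a) + e_\tau(a).
\]
Equivalently, it is a continuous extension of the action of $\cG$ on $\Omega$ to $F_V$ that fixes $\eps$,
the correspondence being $\sigma(u_a) = u_{\sigma a} + e_\sigma(a)$.
The action extends uniquely to the perfect closure of $F_V$.
\end{defn}

\begin{lem} \label{lem:twisting}
Fix a twisting of $V$.
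\begin{enumerate}
\item \label{item:extend} It extends to any finite $\cG$-stable subgroup $V' \supset V$.
\item \label{item:rational} We have $F_V = \Omega(v)$ for some $\cG$-invariant element $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{item:extend})
The map $\sigma \mapsto e_\sigma \circ \sigma^{-1}$ is a $1$-cocycle with values in $\Hom(V,\bF_2)$.
The obstruction to lifting it lies in $H^2(\cG, \Hom(V'/V,\bF_2)) = 0$.

(\ref{item:rational})
Each quadratic subextension of $F_V/\Omega(\eps)$ is ramified exactly at $\eps = \infty$, with conductor $2$.
Hence $F_V$ has a single place over $\infty$,
and its canonical degree is $-2|V| + 2(|V|-1) = -2$.
By Galois descent, $F_V^{\cG}$ is the function field of a curve of genus $0$ over the perfect field $\Omega^{\cG}$.
The place over $\infty$ is a rational point of this curve.
\end{proof}

\subsection{An elliptic curve with a point of order $4$} \label{subsec:curve}

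Let $E$ be the smooth projective model over $\bF_2(\eps)$ of the smooth affine curve
\begin{equation} \label{eq:E}
(\mu^2 + \mu)(\nu^2 + \nu) = \eps .
\end{equation}
The functions $X = \mu^2(\nu^2+\nu)$ and $Y = X\nu$ identify $E$ with the elliptic curve
\[
Y^2 + XY = X^3 + \eps^2 X ,
\]
the inverse being given by $\nu = Y/X$ and $\mu = (X+\eps)/(\nu^2+\nu)$.
We use the origin $O$ of this Weierstrass model.
Then $-(\mu,\nu) = (\mu,\nu+1)$.

The $j$-invariant is $\eps^{-4} \neq 0$, so every automorphism of the curve $E$ is a translation or an involution $P \mapsto P_0 - P$.
The automorphism $(\mu,\nu) \mapsto (\nu+1,\mu)$ has order $4$.
It is therefore the translation by a point $T \in E(\bF_2(\eps))$ of order $4$.
For $P = (\mu,\nu)$ we obtain
\begin{equation} \label{eq:dihedral}
T - P = (\nu,\mu), \qquad 3T - P = (\nu+1,\mu+1), \qquad P + 2T = (\mu+1,\nu+1).
\end{equation}
The only point of order $2$ is $2T$.

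The next lemma is the usual $2$-descent on an ordinary elliptic curve in characteristic $2$ (cf.\ \cite{Vo}).

\begin{lem} \label{lem:descent}
The map $\delta \colon E(F_\infty) \to F_\infty/\wp(F_\infty)$ given by $\delta(P) = X(P)$ and $\delta(O) = 0$ is a homomorphism,
and its kernel is $2E(F_\infty)$.
\end{lem}
\begin{proof}
The $X$-coordinates of the three points of $E$ on a line of slope $m$ add up to $m^2+m$.
Together with $X(-P) = X(P)$, this shows that $\delta$ is a homomorphism.
Suppose $X(P) = m^2+m$ with $m \in F_\infty$.
Then the two remaining points on the line of slope $m$ through $P$ have the same $X$-coordinate, so they coincide.
This point $P_1$ is rational over $F_\infty$ because $F_\infty$ is perfect, and $P = -2P_1$.
\end{proof}

\subsection{Points over additive coverings} \label{subsec:points}

Let $\lambda \in \Omega \setminus \set{0,1}$, and define $\theta$ by $\theta^{-2} = \lambda + 1$.
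Then $(\theta+1)^{-2} = \lambda^{-1}+1$. Put
\[
u = u_{\lambda+1}, \quad u' = u_{\lambda^{-1}+1}, \quad \eta = \theta^2+\theta, \quad
\mu = \theta u + (\theta+1)u' .
\]
From $\theta^2 \wp(u) = \eps = (\theta+1)^2 \wp(u')$ we get
\begin{equation} \label{eq:mu2}
\mu^2 = \theta^2 u + (\theta+1)^2 u' .
\end{equation}
Thus $\mu^2+\mu = \eta(u+u')$ and $\mu^2 + (\theta+1)\mu = \theta u$, so that $\Omega(\mu) = \Omega(u,u')$.
Since $\wp(u+u') = \eps/\eta^2$, we also have
\begin{equation} \label{eq:eps}
\eps = (\mu^2+\mu)(\mu^2+\mu+\eta) = \mu^4 + (\eta+1)\mu^2 + \eta\mu .
\end{equation}
Hence
\[
P_\lambda := (\mu, \mu+\theta)
\]
is a point of the curve (\ref{eq:E}).
Inverting $\lambda$ replaces $\theta$ by $\theta+1$ and does not change $\mu$. Therefore $P_{\lambda^{-1}} = -P_\lambda$.

\begin{lem} \label{lem:action}
Fix a twisting $e$ of a group $V$ containing $\lambda+1$ and $\lambda^{-1}+1$.
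For $\sigma \in \cG$, the point $\sigma P_\lambda$ equals
\[
P_{\sigma\lambda}, \qquad T - P_{\sigma\lambda}, \qquad 3T - P_{\sigma\lambda}, \qquad P_{\sigma\lambda} + 2T
\]
according as $(e_\sigma(\lambda+1), e_\sigma(\lambda^{-1}+1))$ is $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$.
In particular,
\begin{equation} \label{eq:action}
\sigma P_\lambda \equiv (-1)^{e_\sigma(c(\lambda))} P_{\sigma\lambda} + e_\sigma(c(\lambda))\, T \pmod{2T}.
\end{equation}
\end{lem}
\begin{proof}
In the four cases, $\sigma P_\lambda$ is obtained from $P_{\sigma\lambda}$
by adding $0$, $\sigma\theta$, $\sigma\theta+1$, $1$ respectively to both coordinates.
Now use (\ref{eq:dihedral}).
\end{proof}

\begin{lem} \label{lem:order4}
Fix a twisting of $V$ and a continuous homomorphism $\psi \colon \cG \to \bZ/4\bZ$.
Then there exist $\lambda$ and an extension of the twisting to a larger group such that
$\sigma P_\lambda = P_\lambda + \psi(\sigma) T$ for all $\sigma \in \cG$.
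\end{lem}
\begin{proof}
By Artin--Schreier theory there is $\theta \in \Omega$ with $\sigma\theta = \theta + (\psi(\sigma) \bmod 2)$ for all $\sigma$.
Adding to $\theta$ a suitable element of the infinite field $M_0$, we may assume that $\theta \neq 0,1$
and that the group $V'$ generated by $\theta^{-2}$ and $(\theta+1)^{-2}$ meets $V$ trivially.
Put $\lambda = 1+\theta^{-2}$, so that $F_{V'} = \Omega(\mu)$.

Translation by $T$ preserves (\ref{eq:E}) and adds $1$ to the sum of the two coordinates.
So we can extend $\sigma$ to $\Omega(\mu)$ by requiring $\sigma P_\lambda = P_\lambda + \psi(\sigma)T$, and this extension fixes $\eps$.
This is a twisting of $V'$. Together with the given one it defines a twisting of $V \oplus V'$.
\end{proof}

\begin{prop} \label{prop:halving}
If $\sum_i \kappa(\lambda_i) = 0$ in $\Omega \otimes \Omega$,
then $\sum_i \pm P_{\lambda_i} \in 2E(F_\infty)$ for every choice of signs.
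\end{prop}
\begin{proof}
We compute in $F_\infty/\wp(F_\infty)$.
The biadditive map $\Psi_0(a,b) = u_a \cdot b\eps$ on $\Omega \times \Omega$ is symmetric, since
\[
\Psi_0(a,b) + \Psi_0(b,a) = u_a u_b^2 + u_a^2 u_b = ab\,\eps^2 + \wp(u_a u_b)
\]
vanishes by Lemma \ref{lem:linear}.
Hence $a \mapsto \Psi_0(a,a)$ is additive, and
\[
\Psi(a,b) = \Psi_0(a,b) + \Psi_0(\sqrt{ab},\sqrt{ab})
\]
is biadditive and alternating.
The map $\bigwedge^2_{\bF_2} \Omega \to \Omega \otimes \Omega$, $a \wedge b \mapsto a \otimes b + b \otimes a$, is injective.
So the hypothesis gives $\sum_i \Psi(\lambda_i,\lambda_i^{-1}) = 0$.
By Lemma \ref{lem:descent} it remains to check that $\delta(P_\lambda) = \Psi(\lambda,\lambda^{-1})$.

By (\ref{eq:eps}) and Lemma \ref{lem:linear} we may discard all terms $b\mu^{2^j}$.
Thus $\delta(P_\lambda) = \mu^2(\mu^2+\mu+\eta) = \mu^3$.
On the other hand, (\ref{eq:mu2}) and (\ref{eq:eps}) give
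\begin{align*}
\Psi(\lambda,\lambda^{-1})
&= \Psi_0(\lambda+1,\lambda^{-1}+1) + \Psi_0(c(\lambda),1)
 = \eps \Bigl( \frac{u}{(\theta+1)^2} + u + u' \Bigr)
 = \frac{\eps\mu^2}{(\theta+1)^2} \\
&= \Bigl( \frac{\mu^3}{\theta+1} \Bigr)^2 + \frac{\theta\mu^3}{\theta+1}
 = \frac{\mu^3}{\theta+1} + \frac{\theta\mu^3}{\theta+1} = \mu^3 . \qedhere
\end{align*}
\end{proof}

\subsection{A lemma on finite fields}

The following will be used at the end of Section \ref{subsec:gamma}.

\begin{lem} \label{lem:finite}
Let $q = 2^d$ with $d \geq 36$, and let $\alpha,\beta \in \bF_q^*$.
For $a \in \bF_q^*$ put $h_1(a) = \Tr(\alpha a)$ and $h_2(a) = \Tr(\beta/a)$.
Let $D \subset \bF_q^*$ be a subset on which $(h_1,h_2)$ takes each of the values $(1,0)$ and $(0,1)$ an even number of times.
Then there is a subset $D' \subset \bF_q^*$ on which $h_1 = h_2$ and such that
$\sum_{a \in D'} \tens{a} = \sum_{a \in D} \tens{a}$.
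\end{lem}
\begin{proof}
Let $B$ be an $\bF_2$-bilinear form on $\bF_q$ such that $f(a) = B(a,a^{-1})$ vanishes wherever $h_1 = h_2$; that is,
\begin{equation} \label{eq:vanish}
f \cdot (1+h_1+h_2) = 0 \quad \text{on } \bF_q^* .
\end{equation}
By duality it suffices to show that $\sum_{a \in D} f(a) = 0$.
We show that $f$ is a linear combination of $h_1(1+h_2)$ and $h_2(1+h_1)$.

Write $B(u,v) = \sum_{i,j \in \bZ/d\bZ} b_{ij} u^{2^i} v^{2^j}$, where $b_{i+1,j+1} = b_{ij}^2$.
Say that two indices are \emph{far} if their cyclic distance is at least $4$.
The functions $a^m$, $m \in \bZ/(q-1)\bZ$, are linearly independent.
For pairwise far $i,i',j$, let us find the coefficient of $a^{2^i+2^{i'}-2^j}$ in (\ref{eq:vanish}).
A contribution to it corresponds to a congruence modulo $q-1$ of one of the forms
\begin{gather*}
2^i+2^{i'}+2^s \equiv 2^j+2^r, \qquad 2^i+2^{i'}+2^s+2^{s'} \equiv 2^j+2^r, \\
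2^i+2^{i'}+2^s \equiv 2^j+2^r+2^{r'} .
\end{gather*}
Each side is brought to its cyclic binary expansion by at most three carries.
So the common expansion has a nonzero digit in each of the three disjoint intervals $[i,i+3]$, $[i',i'+3]$, $[j,j+3]$.
This is possible only in the last form, and without carries. Then $s = j$ and $\set{r,r'} = \set{i,i'}$.
We conclude that $b_{ij}\alpha^{2^{i'}} = b_{i'j}\alpha^{2^i}$.

Put $b'_{ij} = b_{ij}/(\alpha^{2^i}\beta^{2^j})$.
We have shown $b'_{ij} = b'_{i'j}$ for pairwise far $i,i',j$.
By symmetry $b'_{ij} = b'_{ij'}$ for pairwise far $i,j,j'$.
Given two far pairs $(i,j)$ and $(i',j')$, we can choose a far pair $(i'',j'')$ whose members are far from all four indices, as $d \geq 36$.
Then $b'_{ij} = b'_{i''j} = b'_{i''j''} = b'_{i''j'} = b'_{i'j'}$.
Thus $b'_{ij}$ is a constant $b$ on far pairs, and $b = b^2$.

Subtracting $b\,h_1(1+h_2)$ from $f$ preserves (\ref{eq:vanish}).
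We may thus assume $f = \Tr \phi(a)$, where $\phi$ is a Laurent polynomial with exponents in $\set{0,\pm1,\pm3,\pm7}$.
Put $h = h_1+h_2$. By (\ref{eq:vanish}),
\[
0 = \sum_{a} \bigl(1-(-1)^{f}\bigr)\bigl(1+(-1)^{h}\bigr)
= q-1 + \sum_a (-1)^{h} - \sum_a (-1)^{f} - \sum_a (-1)^{f+h} .
\]
For a nonconstant Laurent polynomial with these exponents, the corresponding sum has absolute value at most $14\sqrt q$ by Weil's bound \cite{We}.
Hence $h$ is nonconstant, while $f$ or $f+h$ is constant.
Evaluating at a zero of $h$, we get $f = 0$ or $f = h = h_1(1+h_2) + h_2(1+h_1)$.
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}

Let $C$ be the elliptic curve $y^2+y = x^3+x^2$ over $\bF_2$, with point at infinity $\infty$.
It has the automorphism
\[
g(x) = x+1, \qquad g(y) = y+x
\]
of order $4$. We have $g^2(x) = x$ and $g^2(y) = y+1$, and the invariant function field is generated by $t = x^2+x$.
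The group $\Gamma$ generated by $g$ acts freely on $C \setminus \set{\infty}$.
We write $N = 1+g+g^2+g^3$ for the trace on functions.

Section \ref{subsec:reduction} reduces Theorem \ref{thm:main} to the following statement,
whose proof occupies Sections \ref{subsec:trace}--\ref{subsec:gamma}.

\begin{prop} \label{prop:relation}
There is an odd multiple $d$ of $3$ with the following property.
Put $q = 2^d$ and $L_q = \bF_q(C)$.
Then there exist elements $\lambda_0,\lambda_1,\lambda_2$ and a finite subset $S$ of $L_q \setminus \set{0,1}$,
and an additive map $\gamma \colon L_q \to \bF_2$, such that
\begin{enumerate}[(a)]
\item \label{rel:special}
$\lambda_0^3+\lambda_0+1 = 0$, $g\lambda_1 = \lambda_1^{-1}$, and $g\lambda_2 = \lambda_2$;
\item \label{rel:kappa}
$\kappa(\lambda_0)+\kappa(\lambda_1)+\kappa(\lambda_2) = \sum_{\lambda \in S} \sum_{m=0}^{3} \kappa(g^m\lambda)$;
\item \label{rel:gamma}
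$\gamma|_{\bF_q} = \Tr$, $\gamma(c(\lambda_1)) = 1$, and $\gamma(c(\lambda_2)) = 0$;
\item \label{rel:split}
$\gamma(N c(\lambda)) = 0$ for every $\lambda \in S$.
\end{enumerate}
\end{prop}

Since $d/3$ is odd, (\ref{rel:special}) implies
\begin{equation} \label{eq:traces}
\Tr(\lambda_0+1) = 1, \qquad \Tr(\lambda_0^{-1}+1) = 0, \qquad \Tr(c(\lambda_0)) = 1 .
\end{equation}

\subsection{Reduction to Proposition \ref{prop:relation}} \label{subsec:reduction}

The inequality $\ed_k(\bZ/8\bZ) \geq 2$ follows from L\"uroth's theorem,
as $\PGL_2(k)$ has no element of order $4$.
It suffices to prove the opposite inequality for $k = \bF_2$.
Fix data as in Proposition \ref{prop:relation}.

Let $W$ be the sum of the regular representation of $G = \bZ/8\bZ$ and of $d$ trivial representations, with coordinates $r_1,\dots,r_d$ on the latter.
Put $M = \bF_2(W)$ and $M_0 = M^G$.
We use the notation of Section \ref{sec:prelim}, with $\Omega \supset M$,
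and write $\chi \colon \cG \to G$ for the restriction map and $\bar\chi$ for its reduction modulo $2$.

\medskip
\emph{Step 1: a twisting.}
Choose $z$ in the function field of the regular representation with $\sigma z = z + \bar\chi(\sigma)$.
Let $b_1,\dots,b_d$ be a basis of $\bF_q \subset \Omega$ over $\bF_2$.
The elements
\[
x_i = z + \sum_{h=1}^d b_h^{2^i} r_h \qquad (i \in \bZ/d\bZ)
\]
are algebraically independent, because the matrix $(b_h^{2^i})$ is invertible.
Choose embeddings $j_i \colon L_q \to \Omega$ with $j_i(x) = x_i$ and $j_i(b) = b^{2^i}$ for $b \in \bF_q$.
If $\sigma \in \cG$ acts on $\bF_q$ by $b \mapsto b^{2^f}$, then $\sigma x_i = x_{i+f} + \bar\chi(\sigma)$. Hence
\[
\sigma \circ j_i = j_{i+f} \circ g^{m_i(\sigma)}, \qquad
m_i(\sigma) \in \bZ/4\bZ, \quad m_i(\sigma) \equiv \chi(\sigma) \pmod 2 .
\]

Let $V_0 \subset L_q$ be the additive group generated by $\bF_q$, $c(\lambda_1)$, $c(\lambda_2)$ and all $g^m c(\lambda)$ with $\lambda \in S$.
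It is finite and $\Gamma$-stable, and $\gamma \circ N$ vanishes on it by (\ref{rel:special}) and (\ref{rel:split}).
So for $a \in V_0$ the quantity
\[
\gamma_m(a) = \gamma(a + ga + \dots + g^{m-1}a)
\]
depends only on $m \in \bZ/4\bZ$, and
\begin{equation} \label{eq:cocycle}
\gamma_{m+m'}(a) = \gamma_m(a) + \gamma_{m'}(g^m a).
\end{equation}
On $V = \sum_i j_i(V_0)$ define
\[
e_\sigma \Bigl( \sum_i j_i(a_i) \Bigr) = \sum_i \gamma_{m_i(\sigma)}(a_i).
\]
To see that this is well defined, suppose $\sum_i j_i(a_i) = 0$.
The independence of the $x_i$ forces all $a_i$ to lie in $\bF_q$.
By (\ref{rel:gamma}) the right-hand side is then $\bar\chi(\sigma) \Tr(\sum_i j_i(a_i)) = 0$.
By (\ref{eq:cocycle}), $e$ is a twisting of $V$.
In what follows we enlarge $V$ and extend $e$ finitely many times, by Lemma \ref{lem:twisting}(\ref{item:extend}),
so that all points considered are defined over the perfect closure of $F_V$.

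\medskip
\emph{Step 2: a point to be halved.}
Put
\begin{align*}
A &= \sum_i P_{j_i\lambda_0}, \\
D &= \sum_i \Bigl( P_{j_i\lambda_1} + P_{j_i\lambda_2}
 + \sum_{\lambda \in S} \sum_{m \in \bZ/4\bZ} (-1)^{\gamma_m(c(\lambda))} P_{j_i g^m\lambda} \Bigr).
\end{align*}
The point $A$ is algebraic over $\bF_2(\eps)$.
On $\bF_q$ we have $e_\sigma = \bar\chi(\sigma)\Tr$. So Lemma \ref{lem:action} and (\ref{eq:traces}) give
\begin{equation} \label{eq:A}
\sigma A = A \ \text{ if } \bar\chi(\sigma) = 0, \qquad
\sigma A = dT - A \ \text{ if } \bar\chi(\sigma) = 1 .
\end{equation}
As $d$ is odd, $A \notin \bZ T$.

We claim that $\sigma D \equiv D + \bar\chi(\sigma)T \pmod{2T}$.
Fix $i$, write $m' = m_i(\sigma)$ and $i' = i+f$, and apply (\ref{eq:action}).
We have $\gamma_{m'}(c(\lambda_1)) = \bar\chi(\sigma)$, and $g^{m'}$ inverts $\lambda_1$ exactly when $\bar\chi(\sigma) = 1$.
The two resulting signs cancel, so $\sigma P_{j_i\lambda_1} \equiv P_{j_{i'}\lambda_1} + \bar\chi(\sigma)T$.
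Next, $\sigma P_{j_i\lambda_2} \equiv P_{j_{i'}\lambda_2}$.
Finally let $\lambda \in S$.
By (\ref{eq:cocycle}), $\sigma$ takes the sum over $m$ with index $i$ to the one with index $i'$, plus a multiple of $T$.
Modulo $2$ this multiple is $\sum_m \gamma_{m'}(g^m c(\lambda)) = m'\gamma(Nc(\lambda)) = 0$.
Summing over the $d$ values of $i$ proves the claim.

Let $Q = A + D$. Modulo $2T$ we have $\sigma Q \equiv Q$ if $\bar\chi(\sigma) = 0$, and $\sigma Q \equiv Q - 2A$ if $\bar\chi(\sigma) = 1$.
By (\ref{rel:kappa}) and Proposition \ref{prop:halving} there is $P \in E(F_\infty)$ with $2P = Q$.
A point whose double is $O$ or $2T$ lies in $\bZ T$. Therefore
\begin{equation} \label{eq:P}
\sigma P \in P + \bZ T \ \text{ if } \bar\chi(\sigma) = 0, \qquad
\sigma P \in P - A + \bZ T \ \text{ if } \bar\chi(\sigma) = 1 .
\end{equation}

\medskip
\emph{Step 3: the compression.}
The set $\Sigma = (P+\bZ T) \cup (P-A+\bZ T)$ has eight elements.
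Define a permutation $\pi$ of $\Sigma$ by
\[
\pi(P+nT) = P-A+nT, \qquad \pi(P-A+nT) = P+(n-d)T .
\]
Its square is the translation by $-dT$. So $\pi$ is an $8$-cycle, and its even powers are the translations by $\bZ T$.
By (\ref{eq:A}) and (\ref{eq:P}), each $\sigma \in \cG$ acts on $\Sigma$ as such a translation if $\bar\chi(\sigma) = 0$,
and as $\pi$ followed by such a translation otherwise.
Thus $\sigma$ acts as $\pi^{\chi'(\sigma)}$, for a continuous homomorphism $\chi' \colon \cG \to \bZ/8\bZ$ with $\chi' \equiv \chi \pmod 2$.

Write $\chi - \chi' = 2\psi$ with $\psi \colon \cG \to \bZ/4\bZ$.
By Lemma \ref{lem:order4}, after extending the twisting there is a point $P_\lambda$ with $\sigma P_\lambda = P_\lambda - d\psi(\sigma)T$.
Replacing $P$ by $P + P_\lambda$ preserves (\ref{eq:P}) and replaces $\chi'$ by $\chi$.
Now $\cG$ acts on $\Sigma$ through a simply transitive action of $G$. In particular $O \notin \Sigma$.

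Let $M_1$ be the field generated over $\bF_2$ by $\eps$ and the Weierstrass coordinates of the points of $\Sigma$.
It is algebraic over $\bF_2(\eps, X(P))$, so its transcendence degree is at most $2$.
The group $\cG$ acts on $M_1$ through a faithful action of $G$.
By Lemma \ref{lem:twisting}(\ref{item:rational}) we have $F_V = \Omega(v)$ with $v$ invariant.
Being fixed by $\Ker\chi$, the field $M_1$ lies in the perfect closure of $M(v)$.
As it is finitely generated, $M_1^{2^s} \subset M(v)$ for some $s$.
Finally, $M(v)$ is the function field of the sum of $W$ and a trivial representation.
So $M_1^{2^s}$ is a compression, and $\ed_{\bF_2}(G) \leq 2$.

\subsection{A relation coming from the trace ideal} \label{subsec:trace}

We turn to Proposition \ref{prop:relation}.
Let $\bF$ be the union of the finite fields of odd degree over $\bF_2$, and put $L = \bF(C)$.
The set $C(\bF)$ is infinite by Hasse's bound.
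In this subsection we arrange (\ref{rel:special}) and (\ref{rel:kappa}).

\begin{lem} \label{lem:trace}
There are $\lambda_0,\lambda_1,\lambda_2 \in L \setminus \set{0,1}$ and a finite subset $S \subset L^*$ satisfying (\ref{rel:special}) and (\ref{rel:kappa}),
such that $1$, $c(\lambda_1)$, $c(\lambda_2)$ are linearly independent over $\bF$.
\end{lem}
\begin{proof}
Let $t_0 \in \bF^*$ be the value of $t$ at some point of $C(\bF)$.
Let $\lambda_0 \in \bF_8$ satisfy $\lambda_0^3+\lambda_0+1 = 0$, and put
\[
\lambda_1 = \frac{x+1}{x}, \qquad \lambda_2 = \lambda_0 \, \frac{t+t_0}{t} .
\]
The zeros and poles of these functions are $\bF$-rational points different from $\infty$.
Condition (\ref{rel:special}) holds, and the linear independence is seen from the poles.
Both properties persist if we raise all three elements to the same power of $2$.

Let $R \subset L \otimes L$ be the $\bF_2$-span of the $\tens{\lambda}$, $\lambda \in L^*$. It is a subring.
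The group $H = \Gamma \times \set{1,\iota}$ acts on it, where $\Gamma$ acts diagonally and $\iota$ exchanges the factors.
The sum of the $H$-translates of $\tens{\lambda}$ is $\sum_m \kappa(g^m\lambda)$.
These sums span an ideal $\mathfrak t$ of $R^H$.
The element $\kappa = \kappa(\lambda_0)+\kappa(\lambda_1)+\kappa(\lambda_2)$ lies in $R^H$, and $\kappa(\lambda)^2 = \kappa(\lambda^2)$.
So it suffices to show that $\kappa$ lies in the radical of $\mathfrak t$.

Since $R$ is integral over $R^H$, we have to show that $\kappa$ belongs to every prime ideal $\mathfrak p$ of $R$ containing $\mathfrak t$.
Let $\omega(\lambda)$ be the image of $\tens{\lambda}$ in the residue field of $\mathfrak p$.
This is a character of $L^*$, and the sum of its $H$-translates is zero.
By the linear independence of characters, $\omega$ has a nontrivial stabilizer in $H$.
Hence it is fixed by one of the involutions $\iota$, $\iota g^2$, $g^2$.
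In the first two cases $\omega(\lambda) = \omega(\lambda)^{-1}$, and so $\omega(\lambda) = 1$, for all $\lambda \in \bF(x)^*$.
Then $\kappa \in \mathfrak p$.

Suppose that $\omega$ is fixed by $g^2$.
Take a minimal prime $\mathfrak q \subset \mathfrak p$ of $R$.
It is the contraction of a prime of $L \otimes L$.
The residue field $L'$ of the latter contains $R/\mathfrak q$ and receives two embeddings $\phi_1,\phi_2$ of $L$.
Choose a valuation ring $\cO'$ of $L'$ dominating the localization of $R/\mathfrak q$ at $\mathfrak p$.
For every $\lambda \in L^*$, the quotient $\phi_1(\lambda)/\phi_2(\lambda)$ is a unit of $\cO'$ with residue $\omega(\lambda)$.
Hence $\phi_1^{-1}(\cO') = \phi_2^{-1}(\cO')$. Call this valuation ring $(\cO,\idealm)$.
It is either $L$ or the local ring of a closed point of $C_{\bF}$.
We have $\omega = 1$ on $1+\idealm$. There are three cases.

If $\cO$ is the local ring at $\infty$, then $\omega(\lambda_1) = 1$ and $\omega(\lambda_2) = \omega(\lambda_0)$. So $\kappa \in \mathfrak p$.

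If $g^2\cO \neq \cO$, then $\omega$ is trivial on $1+\idealm$ and on $1+g^2\idealm$.
These groups generate $L^*$ by weak approximation. So $\omega = 1$ and $\kappa \in \mathfrak p$.

In the remaining case $g^2\cO = \cO$, $y \in \cO$, and $\lambda_0,\lambda_1,\lambda_2 \in \cO^*$.
Put $\cO_0 = \cO \cap \bF(x)$.
From $g^2 y = y+1$ we see that $\cO = \cO_0 + \cO_0\, y$ and that $y+f \in \cO^*$ for all $f \in \cO_0$.
The invariance of $\omega$ gives $\omega(1+(y+f)^{-1}) = 1$.
Thus the two embeddings of $\cO/\idealm$ induced by $\phi_1$ and $\phi_2$ agree on the residues of all $y+f$, and so they are equal.
Hence $\omega = 1$ on $\cO^*$, and again $\kappa \in \mathfrak p$.
\end{proof}

We keep these $\lambda_0,\lambda_1,\lambda_2$ and will modify $S$.
The right-hand side of (\ref{rel:kappa}) depends only on $\sum_{\lambda \in S} \tens{\lambda}$,
and it does not change if an element of $S$ is replaced by its inverse.
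Here and below we identify finite subsets of $L^*$ with formal sums with coefficients in $\bF_2$, so that repeated elements cancel.

\subsection{Six-term relations} \label{subsec:hexads}

Let $\bar N \colon L \to L/\bF$ be the map induced by $N$.

\begin{defn}
An element $z \in L^*$ is \emph{good} if $\bar N(z) \neq 0$ and $\bar N(z^{-1}) \neq 0$.
A \emph{hexad} consists of six elements $z_1,\dots,z_6 \in L^*$, distinct modulo $\bF^*$,
together with constants $\xi_1,\dots,\xi_6 \in \bF$, such that
\begin{enumerate}[(H1)]
\item $\sum_i \xi_i \, z_i^2 \otimes z_i^{-1} = 0$ in $L \otimes_{\bF} L$;
\item $\sum_{i \in I} \xi_i z_i \neq 0$ for every nonempty proper subset $I$ of $\set{1,\dots,6}$;
\item $\bar N$ is injective on the $\bF$-span of the $z_i$, and on that of the $z_i^{-1}$.
\end{enumerate}
\end{defn}

By (H1) we have $\sum_i \xi_i z_i = 0$, and by (H3) the members of a hexad are good.

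\begin{lem} \label{lem:hexad}
\begin{enumerate}
\item \label{item:good} For every $z \in L^*$, the tensor $\tens{z}$ is a sum of tensors $\tens{z'}$ with $z'$ good.
\item \label{item:link} If $z$ and $z'$ are good, there are two hexads with a common member, one containing $z$ and the other containing $z'$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $p_1,\dots,p_4 \in C(\bF)$ whose $\Gamma$-orbits consist of $16$ distinct points,
at all of which $z$ (and $z'$, in (\ref{item:link})) is a unit.
Say that $\rho \in L$ is \emph{separating} if it takes $16$ distinct values in $\bP^1(\bF)$ at these points, with $\rho(p_1) = 0$ and $\rho(p_3) = \infty$.
Such functions exist by weak approximation.

For separating $\rho$, let $B \subset \bF(\rho)$ be the ring of rational functions in $\rho$ with poles only at $\rho(p_1),\dots,\rho(p_4)$.
A nonconstant $w \in B$ has a pole at some $p_i$ and is regular at the other three points of its orbit. Therefore
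\begin{equation} \label{eq:pole}
\bar N(zw) \neq 0 \quad\text{and}\quad \bar N(z^{-1}w) \neq 0 \qquad \text{for } w \in B \setminus \bF .
\end{equation}
Put $l_1 = \rho$, $l_2 = \rho+\rho(p_2)$, $l_3 = 1$ and $l_4 = \rho+\rho(p_4)$. These are units of $B$.

(\ref{item:good})
The elements $\tens{l_1}$, $\tens{l_2}$, $\tens{l_4}$ lie in $\bF'(\rho) \otimes \bF'(\rho)$ for a finite field $\bF'$.
This ring is a finite product of domains of transcendence degree $2$.
So the three elements satisfy a nonzero polynomial equation over $\bF_2$.
Dividing by one of its monomials, we get $1 = \sum \tens{w}$ for some nonconstant units $w$ of $B$.
Then $\tens{z} = \sum \tens{zw}$, and each $zw$ is good by (\ref{eq:pole}).

(\ref{item:link})
Since $\bF$ is infinite, we can prescribe the values of $\rho$ so that both $\rho$ and $\rho' = \rho z/z'$ are separating.
As $z\rho = z'\rho'$, it suffices to construct a hexad containing $z$ and $z\rho$.

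Write $l_i = a_i\rho+b_i$ and $[ij] = a_i b_j + a_j b_i$, which is nonzero for $i \neq j$.
For each pair $\set{i,j} \subset \set{1,2,3,4}$, with complement $\set{r,s}$, put
\[
z_{ij} = z \, \frac{l_i l_j}{l_3 l_4}, \qquad \xi_{ij} = [ij][rs]^2 .
\]
The $z_{ij}$ are distinct modulo $\bF^*$, and $z_{34} = z$, $z_{14} = z\rho$.
Condition (H3) follows from (\ref{eq:pole}) and the goodness of $z$.

Put $Z_i = l_i^2 \otimes l_i^{-1} \in L \otimes_{\bF} L$.
The matrix with rows $(a_i Z_i, b_i Z_i, a_i^2, b_i^2)$ kills the vector $(1 \otimes \rho, 1, \rho^2 \otimes 1, 1)$.
So its determinant $\sum \xi_{ij} Z_i Z_j$ vanishes, which gives (H1).

For (H2), suppose $\sum_{\set{i,j} \in I} \xi_{ij} l_i l_j = 0$.
View the $l_i$ as binary linear forms and evaluate at the zero of $l_1$.
Up to the common factor $[12][13][14]$, the pairs not containing $1$ contribute
\[
[23][14], \qquad [24][13], \qquad [34][12],
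\]
and the other pairs contribute zero.
These three numbers are nonzero and their sum is zero. So no one or two of them have sum zero.
Thus $I$ contains all or none of the pairs not containing $1$.
The same holds with $2$, $3$ or $4$ in place of $1$. Hence $I$ is empty or contains all six pairs.
\end{proof}

\subsection{Choice of $\gamma$ and $S$} \label{subsec:gamma}

By Lemmas \ref{lem:trace} and \ref{lem:hexad}(\ref{item:good}), there is a finite set $S_0$ of good elements satisfying (\ref{rel:kappa}).
By Lemma \ref{lem:hexad}(\ref{item:link}), there is a finite collection of hexads
whose set of members $Z$ contains $S_0 \cup S_0^{-1}$, and in which any two hexads are joined by a chain of overlapping ones.

\medskip
\emph{Choice of $\gamma$.}
Let $U \subset L$ be the $\bF$-span of $1$, $c(\lambda_1)$, $c(\lambda_2)$ and all $N(z^{\pm1})$ with $z \in Z$.
Extend $1$, $c(\lambda_1)$, $c(\lambda_2)$ to a basis of $U$.
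The linear forms $\ell$ on $U$ with $\ell(1) = 1$ form an affine space, whose coordinates are the values of $\ell$ on the other basis elements.
On this space
\[
\alpha_z = \ell(N(z)), \qquad \beta_z = \ell(N(z^{-1})) \qquad (z \in Z)
\]
are polynomials of degree $1$.
For each of our hexads and each pair of subsets $I,J \subset \set{1,\dots,6}$, put
\[
\Pi_{I,J} = \sum_{i \in I} \xi_i \alpha_{z_i} + \sum_{i \in J} \xi_i \alpha_{z_i}^2 \beta_{z_i} .
\]
Call the pair $(I,J)$ \emph{proper} if at least one of $I,J$ is a nonempty proper subset.

We claim that $\Pi_{I,J}$ is a nonzero polynomial for every proper pair.
If $J$ is empty or full, the second sum vanishes by (H1), and the first has nonzero linear part by (H2) and (H3).
Suppose $J$ is nonempty and proper.
Take bases $(w_r)$ and $(w'_s)$ of the spans of the $z_i$ and of the $z_i^{-1}$, and write
\[
\sum_{i \in J} \xi_i \, z_i^2 \otimes z_i^{-1} = \sum_{r,s} b_{rs} \, w_r^2 \otimes w'_s .
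\]
This tensor is nonzero, because its image under multiplication is nonzero by (H2).
The cubic part of $\Pi_{I,J}$ is $\sum b_{rs} y_r^2 y'_s$,
where $y_r$ and $y'_s$ are the linear parts of $\ell(N w_r)$ and $\ell(N w'_s)$.
By (H3) the $y_r$ are linearly independent, and so are the $y'_s$.
There is no nontrivial relation $\sum_r y_r^2 m_r = 0$ with linear forms $m_r$. So the cubic part is nonzero, as claimed.

Choose $\bF_q \subset \bF$, with $q = 2^d$, $3 \mid d$ and $d \geq 36$, so large that
all the above data are defined over $\bF_q$,
and that $q/2$ exceeds the degree of the product of all $\alpha_z$, $\beta_z$ and all $\Pi_{I,J}$ with $(I,J)$ proper.
Note that $d$ is odd.
This product cannot vanish identically when each coordinate runs through a set of at least $q/2$ values.
So there is an $\bF_q$-rational form $\ell$ at which it is nonzero and which satisfies
\[
\Tr \ell(c(\lambda_1)) = 1, \qquad \Tr \ell(c(\lambda_2)) = 0 .
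\]
From now on $\alpha_z$, $\beta_z$, $\Pi_{I,J}$ denote the values at this $\ell$.
Extend $\ell$ from $U \cap L_q$ to an $\bF_q$-linear form on $L_q$, and put $\gamma = \Tr \circ \ell$.
Then (\ref{rel:gamma}) holds.

\medskip
\emph{Choice of $S$.}
Define the \emph{type} of $\lambda \in L_q^*$ to be the pair $(\gamma(N(\lambda)), \gamma(N(\lambda^{-1})))$.
Condition (\ref{rel:split}) says that $S$ has no element of type $(1,0)$ or $(0,1)$.
For $a \in \bF_q^*$ and $z \in Z$, the type of $az$ is $(\Tr(\alpha_z a), \Tr(\beta_z/a))$.
For a subset of $\bF_q^* Z$, count modulo $2$ its elements of type $(1,0)$ and its elements of type $(0,1)$ in each coset $\bF_q^* z$.
We call the resulting vector, which has one component in $\bF_2^2$ for each coset, the \emph{defect} of the subset. It is additive.

Apply the map $u \otimes v \mapsto \gamma(u^2 v)$ to the relation (\ref{rel:kappa}) for $S_0$.
By (\ref{rel:gamma}) and (\ref{eq:traces}) we get
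\[
\sum_{\lambda \in S_0} \gamma(N c(\lambda)) = \gamma(c(\lambda_0)) + \gamma(c(\lambda_1)) + \gamma(c(\lambda_2)) = 1+1+0 = 0 .
\]
Replace each element of $S_0$ of type $(0,1)$ by its inverse.
We obtain $S_1 \subset Z$ satisfying (\ref{rel:kappa}), with no element of type $(0,1)$ and an even number of elements of type $(1,0)$.
So the components of the defect of $S_1$ add up to $(0,0)$.

We use the hexads to cancel this defect. For a hexad and $r \in \bF_q$, consider the formal sum
\[
D_r = \sum_{i=1}^6 \sum_{a \in \bF_q^*} \Tr(r\xi_i/a) \, [a z_i] .
\]
For $b,\alpha,\beta \in \bF_q$ and $0 \leq j < d$, expanding the traces gives the following sums over $a \in \bF_q^*$:
\begin{gather*}
\sum_a \Tr(b/a)\, a^{2^j-1} = \begin{cases} b & (j = 1), \\ 0 & (j \neq 1), \end{cases} \qquad
\sum_a \Tr(b/a)\Tr(\alpha a) = \Tr(b\alpha), \\
\sum_a \Tr(b/a)\Tr(\beta/a) = 0, \qquad
\sum_a \Tr(b/a)\Tr(\alpha a)\Tr(\beta/a) = \Tr(b\alpha^2\beta).
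\end{gather*}
The map
\[
L_q \otimes L_q \to \prod_{0 \leq j < d} L_q \otimes_{\bF_q} L_q, \qquad u \otimes v \mapsto (u^{2^j} \otimes v)_j
\]
is injective, by the decomposition $\bF_q \otimes \bF_q \cong \bF_q^d$.
So the first formula and (H1) show that $\sum_{\lambda \in D_r} \tens{\lambda} = 0$.
Thus adding $D_r$ preserves (\ref{rel:kappa}).
By the other three formulas, the defect of $D_r$ at the coset of $z_i$ is
\[
\Bigl( \Tr\bigl(r\xi_i(\alpha_{z_i} + \alpha_{z_i}^2\beta_{z_i})\bigr), \ \Tr\bigl(r\xi_i \alpha_{z_i}^2\beta_{z_i}\bigr) \Bigr).
\]

Consider a linear form on the space of defects which kills the defects of all $D_r$, for all our hexads.
Let $(s_z,s'_z) \in \bF_2^2$ be its coefficients at the coset of $z$.
For a hexad put $I = \set{i \mid s_{z_i} = 1}$ and $J = \set{i \mid s_{z_i} + s'_{z_i} = 1}$.
Then $\Tr(r\,\Pi_{I,J}) = 0$ for all $r$, so $\Pi_{I,J} = 0$, and $(I,J)$ is not proper.
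Hence $(s_z,s'_z)$ is constant on each hexad, and therefore on $Z$.
Such a form also kills the defect of $S_1$.
It follows that the defect of $S_1$ is a sum of defects of sets $D_r$.
Adding these to $S_1$, we obtain a subset $S_2 \subset \bF_q^* Z$ which satisfies (\ref{rel:kappa}) and has defect zero.

Finally, since $\alpha_z\beta_z \neq 0$ and $\tens{az} = \tens{a}\tens{z}$, we can apply Lemma \ref{lem:finite} to the part of $S_2$ in each coset $\bF_q^* z$.
This yields $S \subset \bF_q^* Z$ with $\sum_{\lambda \in S} \tens{\lambda} = \sum_{\lambda \in S_2} \tens{\lambda}$
and with no element of type $(1,0)$ or $(0,1)$.
Its elements are good, so they are different from $1$.
It satisfies (\ref{rel:kappa}) and (\ref{rel:split}).
This completes the proof of Proposition \ref{prop:relation}, and of Theorem \ref{thm:main}. \qed

\section{Cyclic groups of higher order} \label{sec:higher}

The parameter saved in Theorem \ref{thm:main} can be saved once in every three Witt components.

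\begin{thm} \label{thm:higher}
For every field $k$ of characteristic $2$ and every $n \geq 0$,
\[
\ed_k(\bZ/2^n\bZ) \leq \lceil 2n/3 \rceil .
\]
In particular $\ed_k(\bZ/2^n\bZ) < n$ for all $n \geq 3$.
\end{thm}
\begin{proof}
For $n \leq 2$ this is the bound given by Witt vectors. Let $n \geq 3$, and consider the exact sequence
\[
0 \to \bZ/2^{n-3}\bZ \to \bZ/2^n\bZ \to \bZ/8\bZ \to 0 .
\]
Take a field $F \supset k$ and a class $a \in H^1(F,\bZ/2^n\bZ)$.
By Theorem \ref{thm:main}, the image of $a$ in $H^1(F,\bZ/8\bZ)$ comes from a class over a subfield $F_1$ of transcendence degree at most $2$.
This class lifts to $a_1 \in H^1(F_1,\bZ/2^n\bZ)$, because $H^2(F_1,\bZ/2^{n-3}\bZ) = 0$.
Over $F$, the difference $a - a_1$ comes from $H^1(F,\bZ/2^{n-3}\bZ)$.
By induction it is defined over a subfield $F_2$ of transcendence degree at most $\lceil 2n/3 \rceil - 2$.
Then $a$ is defined over $F_1F_2$.
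\end{proof}

\begin{rem} \label{rem:inseparable}
Let $k$ be algebraically closed, let $W$ be a faithful representation of $\bZ/8\bZ$,
and let $M_1 \subset k(W)$ be a compression of transcendence degree $2$.
Then $M_1$ is not rational over $k$, since the plane Cremona group in characteristic $p$ has no element of order $p^3$ \cite{Do}.
A separably unirational surface is rational by Castelnuovo's criterion \cite{Za}.
Hence $k(W)/M_1$ is not separable.
In other words, the value $3$ predicted by Ledet is the correct one if only separable compressions are allowed.
\end{rem}

\begin{rem}
Our argument is specific to characteristic $2$, and it decides nothing about Ledet's conjecture for odd $p$.
We also do not know whether $\ed_k(\bZ/2^n\bZ)$ tends to infinity with $n$.
\end{rem}

\begin{thebibliography}{BRV}

\bibitem[BF]{BF}
G.~Berhuy and G.~Favi,
\emph{Essential dimension: a functorial point of view (after A.~Merkurjev)},
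Doc. Math. \textbf{8} (2003), 279--330.

\bibitem[BRV]{BRV}
P.~Brosnan, Z.~Reichstein and A.~Vistoli,
\emph{Essential dimension in mixed characteristic},
Doc. Math. \textbf{23} (2018), 1587--1600.

\bibitem[BR]{BR}
J.~Buhler and Z.~Reichstein,
\emph{On the essential dimension of a finite group},
Compositio Math. \textbf{106} (1997), 159--179.

\bibitem[Do]{Do}
I.~Dolgachev,
\emph{On elements of order $p^s$ in the plane Cremona group over a field of characteristic $p$},
Proc. Steklov Inst. Math. \textbf{264} (2009), 48--55.

\bibitem[Fl]{Fl}
M.~Florence,
\emph{On the essential dimension of cyclic $p$-groups},
Invent. Math. \textbf{171} (2008), 175--189.

\bibitem[KM]{KM}
N.~Karpenko and A.~Merkurjev,
\emph{Essential dimension of finite $p$-groups},
Invent. Math. \textbf{172} (2008), 491--508.

\bibitem[Le]{Le}
A.~Ledet,
\emph{On the essential dimension of $p$-groups},
Galois theory and modular forms, Dev. Math. \textbf{11}, Kluwer, 2004, 159--172.

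\bibitem[Me]{Me}
A.~Merkurjev,
\emph{Essential dimension: a survey},
Transform. Groups \textbf{18} (2013), 415--481.

\bibitem[RV]{RV}
Z.~Reichstein and A.~Vistoli,
\emph{Essential dimension of finite groups in prime characteristic},
C. R. Math. Acad. Sci. Paris \textbf{356} (2018), 463--467.

\bibitem[Se]{Se}
J.-P.~Serre,
\emph{Galois cohomology},
Springer, 1997.

\bibitem[To]{To}
D.~Tossici,
\emph{Essential dimension of infinitesimal commutative unipotent group schemes},
Boll. Unione Mat. Ital. \textbf{12} (2019), 575--581.

\bibitem[Vo]{Vo}
J.~F.~Voloch,
\emph{Explicit $p$-descent for elliptic curves in characteristic $p$},
Compositio Math. \textbf{74} (1990), 247--258.

\bibitem[We]{We}
A.~Weil,
\emph{On some exponential sums},
Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\bibitem[Za]{Za}
O.~Zariski,
\emph{On Castelnuovo's criterion of rationality $p_a = P_2 = 0$ of an algebraic surface},
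Illinois J. Math. \textbf{2} (1958), 303--315.

\end{thebibliography}

\end{document}
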